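\documentclass[11pt]{amsart}
\usepackage{amssymb,colonequals,enumitem,fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{On the least degree of a smooth hypersurface section over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the range of degrees in which Poonen's Bertini theorem holds uniformly. For a smooth variety of dimension $m$ and degree $\delta$ over a finite field, his density formula is valid for hypersurfaces of degree at least $\delta^{\theta+o(1)}$, where $\theta<1/(m+2)$ is explicit and optimal. In dimension at least three, the same exponent is optimal for the existence of a single smooth section. For smooth hypersurfaces, and in particular for plane curves, the threshold for existence has exact order $\sqrt{\log\delta}$. The proofs use a new form of the closed point sieve and a Kneser-type inequality for Hilbert functions.
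\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\bP^n$ be a smooth variety of dimension $m$ and degree $\delta$ over a field $k$. When $k$ is infinite, Bertini's theorem provides a hyperplane over $k$ that is transverse to $X$. When $k=\bF_q$, the same is true if $q\geq\delta(\delta-1)^m$ \cite{Bal03}, but not in general. In fact, Asgarli and Freidin \cite{AF} showed that a positive proportion of smooth plane curves are tangent to every $\bF_q$-line, and estimated this proportion.

Katz \cite{Kat99} asked whether hypersurfaces can take the place of hyperplanes. Gabber \cite{Gab01} and Poonen \cite{Poo04} proved that they can. Say that a form $f$ defines a \textbf{smooth section} of $X$ if $X\cap\{f=0\}$ is smooth of dimension $m-1$, and let $\mu_d(\cP_X)$ be the proportion of forms of degree $d$ with this property. Poonen's theorem states that $\mu_d(\cP_X)\to\zeta_X(m+1)^{-1}$ as $d\to\infty$. He also showed that no bound on $d$ works for all $X$ \cite[Theorem 3.1]{Poo04}.

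How large must $d$ be in terms of $\delta$? The best effective result known to us is due to Bruce and Li \cite[Theorem B]{BL20}, and rests on the error term of Bucur and Kedlaya \cite{BK12}. It produces a smooth section once $d$ is at least of order $(\delta\,\zeta_X(m+\frac12))^m$. This quantity is never less than $\delta^m$, and it can be exponential in a power of $\delta$. We show that the correct scale is $\delta^\theta$, where
\begin{align*}
\theta=\theta(m,n)\colonequals\max_{1\leq c\leq n-m}\ \frac{c-1}{c(m+c)}\ \leq\ \frac{1}{m+2+2\sqrt{m+1}}.
\end{align*}

\begin{theorem}\label{thm:density}
Let $X\subset\bP^n$ be a smooth quasi-projective subscheme of pure dimension $m\geq1$ over $\bF_q$, whose closure has degree $\delta\geq2$. There is a constant $C$, depending only on $m$ and the characteristic, such that
\begin{align}\label{eq:main}
\bigl|\zeta_X(m+1)\,\mu_d(\cP_X)-1\bigr|\leq\frac{1}{\delta d}\qquad\text{for all }d\geq C\delta^{\theta}(\log\delta)^4.
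\end{align}
Whenever $\theta>0$, the exponent $\theta$ cannot be lowered, for any $m$, $n$ and $q$.
\end{theorem}

For fixed $m<n$ and $q$, let $D(\delta)$ be the least integer such that every smooth projective $X\subset\bP^n$ of pure dimension $m$ and degree between $2$ and $\delta$ has smooth sections of all degrees $d\geq D(\delta)$.

\begin{theorem}\label{thm:existence}
Fix $q$ and $1\leq m<n$. There is a constant $C$ such that the following hold for all large $\delta$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $n=m+1$, then $C^{-1}\sqrt{\log\delta}\leq D(\delta)\leq C\sqrt{\log\delta}$.
\item If $n\geq m+2$ and $m\geq3$, or if $(m,n)=(2,4)$, then $\delta^{\theta}/\log\delta\leq D(\delta)\leq C\delta^{\theta}(\log\delta)^4$.
\end{enumerate}
\end{theorem}

\section{Overview of the paper}\label{sect:overview}

Here we fix notation, explain the origin of the exponent $\theta$, and outline the proofs.

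Let $p$ be the characteristic of $\bF_q$, and let $R_d$ be the space of forms of degree $d$ in $\bF_q[x_0,\dots,x_n]$. We write $\mu_d$ for the uniform probability measure on $R_d$ and $\bE$ for its expectation. The degree of a quasi-projective scheme is that of its closure. The \textbf{jet} of $f$ at a closed point $P\in\bP^n$ is the restriction of $f$ to the subscheme defined by $\mathfrak m_P^2$. For a closed point $P\in X$, put
\begin{align*}
\cT_P=\{f\in R_d \mid f(P)=0\text{ and }df\text{ vanishes on }T_PX\},\qquad w_P=q^{-(m+1)\deg P}.
\end{align*}
A form defines a smooth section exactly when it lies in no $\cT_P$. If the jet at $P$ is uniformly distributed, then $\mu_d(\cT_P)=w_P$. The \textbf{weight} of a set $Z$ of closed points of $X$ is $w(Z)=\sum_{P\in Z}w_P$. For any subset $Z\subset\bP^n$, we denote by $h_Z(t)$ the codimension in $R_t$ of the forms vanishing on $Z$.

Three standard facts about a reduced scheme $V\subset\bP^n$ of degree $\delta$ will be used.
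\begin{enumerate}[label=(F\arabic*)]
\item If $\dim V\leq k$, then $\#V(\bF_q)\leq2\delta q^k$, where $\delta$ is the total degree of the components \cite{GL02}.
\item If $V$ has pure dimension $k$, then $h_V(t)\leq\delta\binom{t+k}{k}$ \cite{Cha89}.
\item If $V$ is equidimensional, the differentials of the forms of degree $\delta$ vanishing on $V$ span the conormal space at every smooth point. These forms can be taken to be cones over general projections of $V$ \cite{Mum70}.
\end{enumerate}
By (F1), the points of degree $s$ on $X$ have total weight at most $2\delta q^{-s}$. In particular, $w(X)\leq2\delta$.

To see where $\theta$ comes from, let $Q=q^r$. A smooth variety of codimension $c$ and degree $\delta\asymp Q^c$ can pass through every $\bF_Q$-point of $\bP^{m+c}$. For such a variety, $\log\zeta_X(m+1)$ is at least of order $Q^{c-1}/r$, while $\dim R_d\asymp d^{m+c}$. Poonen's formula therefore predicts less than one smooth section until $d^{m+c}$ is about $\delta^{(c-1)/c}$. Theorem~\ref{thm:density} says that, up to logarithms, nothing worse can happen. For large $n$, the exponent is $1/6$ for curves, $2/15$ for surfaces and $1/9$ for threefolds.

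The difficulty is that $\zeta_X(m+1)^{-1}$ can be as small as $\exp(-d^{\,m+c-o(1)})$. This is far below the probability that $f$ vanishes on a line, so the dependencies among the events $\cT_P$ cannot be absorbed into an absolute error term. We use instead an exact expansion from which the main term factors out.

Theorem~\ref{thm:density} can be iterated, because its constant does not depend on $n$. Since $\prod_{j=2}^m(1+\frac1{j+2})=\frac{m+3}{4}$, a smooth projective variety of dimension $m\geq2$ and degree $\delta$ contains a smooth curve of degree $O_{m,p}(\delta^{(m+3)/4})$ cut out by $m-1$ hypersurfaces.

Two cases are missing from Theorem~\ref{thm:existence}: curves with $n\geq3$ and surfaces with $n\geq5$. There we determine the threshold for the density formula, but not the threshold for existence. For such surfaces our results give $\delta^{1/8-o(1)}\leq D(\delta)\leq\delta^{2/15+o(1)}$.

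Section~\ref{sect:tools} studies when local conditions are independent. In Section~\ref{sect:lower} we construct varieties with no smooth section of small degree. Section~\ref{sect:upper} contains the sieve and the proof of \eqref{eq:main}. Section~\ref{sect:hyp} treats hypersurfaces and completes the proofs.

\section{Independence of local conditions}\label{sect:tools}

Let $Z$ be a finite set of closed points of $\bP^n$. We say that $P\in Z$ is \textbf{$t$-isolated in $Z$} if, for one (equivalently, every) geometric point $z$ over $P$, some form of degree $t$ over $\overline\bF_q$ vanishes at all geometric points of $Z$ except $z$, and not at $z$. This property persists when $t$ increases. We call $P$ \textbf{$t$-free} if it is $t$-isolated in $\{P\}$, that is, if $h_P(t)=\deg P$.

\begin{lemma}\label{lem:interp}
Let $P$ be a closed point and $Z$ a finite set of closed points.
\begin{enumerate}[label=\textup{(\alph*)}]
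\item We have $h_P(t)\geq\min(\deg P,t+1)$.
\item If $P$ is $t$-isolated in $Z$ and $d\geq2t+1$, then the jet at $P$ of a random $f\in R_d$ is uniform and independent of its jets along $Z\setminus\{P\}$.
\item If $P$ is $t$-free and some element of $R_u$ vanishes on $Z$ but not at $P$, then $P$ is $(t+u)$-isolated in $Z\cup\{P\}$.
\item If $P$ is $t$-free and $P'\neq P$, then some element of $R_{t+1}$ vanishes at $P$ but not at $P'$.
\end{enumerate}
\end{lemma}

\begin{proof}
These are statements of linear algebra, so we may work over $\overline\bF_q$. For (a), use products of linear forms. For (b), if $g$ isolates $z$, then the multiples of $g^2$ realize every jet at $z$ and have zero jet at the other points. For (c), multiply the two forms.

For (d), let $g_z$ be the forms isolating the points $z$ over $P$, and let $z'$ lie over $P'$. If $g_z(z')\neq0$ for some $z$, multiply $g_z$ by a linear form vanishing at $z$ but not at $z'$. Otherwise, take a form that is nonzero at $z'$ and subtract a combination of the $g_z$ so that it vanishes on $P$.
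\end{proof}

The next lemma shows that dependent points impose few conditions in lower degree. Its proof adapts the transform used to prove Kneser's theorem for linear codes \cite{MZ15}.

\begin{lemma}\label{lem:growth}
Let $a,\rho$ be positive integers, let $U$ be a finite set of closed points, and let $U^*$ be the set of points that are not $2\rho a$-isolated in $U$. Then
\begin{align*}
h_{U^*}(a)\leq\frac{2}{\rho}\,h_U(2\rho a).
\end{align*}
\end{lemma}

\begin{proof}
No point is $2\rho a$-isolated in $U^*$, since an isolating form could be corrected on $U\setminus U^*$ by the forms isolating those points. So we may assume that $U=U^*\neq\emptyset$.

Let $\Lambda$ be the algebra of $\overline\bF_q$-valued functions on the geometric points of $U$. Choose a linear form $\ell$ vanishing at none of them, and let $A\subset\Lambda$ consist of the functions $g/\ell^a$ with $\deg g=a$. The span $A^j$ of the $j$-fold products has dimension $h_U(ja)$. The space $A$ contains $1$ and generates $\Lambda$, and $A^{2\rho}$ contains no function supported at exactly one point.

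Fix $1\leq j\leq\rho$. Consider the pairs $(M,B)$ of subspaces, both containing $1$, such that
\begin{align*}
MB\subset A^{j+1}\qquad\text{and}\qquad\dim M+\dim B=\dim A^j+\dim A.
\end{align*}
One such pair is $(A^j,A)$. Choose one with $\dim B$ minimal. If $u\in M$ is a unit of $\Lambda$, then $(M+uB,\,B\cap u^{-1}M)$ is again such a pair, so $uB\subset M$ by minimality. The units in $M$ span $M$, and hence $MB\subset M$. The algebra $B_j$ generated by $B$ therefore satisfies $B_j\subset M\subset A^{j+1}$, and
\begin{align*}
\dim A^{j+1}\geq\dim A^j+\dim A-\dim B_j.
\end{align*}
If $\dim B_j\leq\frac12\dim A$ for every $j\leq\rho$, we get $\dim A^{\rho+1}\geq\frac\rho2\dim A$, which suffices.

Otherwise $A^{\rho+1}$ contains nonzero orthogonal idempotents $\epsilon_1,\dots,\epsilon_k$ with $k>\frac12\dim A$. Each chain $\epsilon_iA^0\subset\epsilon_iA^1\subset\dots\subset\epsilon_iA^{\rho-1}$ lies in $A^{2\rho}$. It is strictly increasing, because a repeated term would be a nonzero ideal of $\Lambda$ and would contain a function supported at one point. Thus $\dim A^{2\rho}\geq\rho k\geq\frac\rho2\dim A$.
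\end{proof}

Finally, we need a version of Poonen's $p$-th power argument \cite[Lemma 2.6]{Poo04}, which was made quantitative in \cite{BK12}. Our version measures a point by its Hilbert function instead of its degree. Throughout the paper, we put
\begin{align*}
d'\colonequals\lfloor(d-1)/p\rfloor.
\end{align*}

\begin{lemma}\label{lem:tail}
Let $X\subset\bP^n$ be smooth and quasi-projective, of pure dimension $m\geq1$ and degree $\delta$. Let $Z$ be a finite, possibly empty, set of closed points of $\bP^n$, and let $f$ be uniform among the elements of $R_d$ having given jets along $Z$. The probability that $f\in\cT_P$ for some $P\in X$ with $h_{Z\cup\{P\}}(d')-h_Z(d')\geq K$ is at most $(2n\delta d)^{C}q^{-K}$, where $C$ depends only on $m$.
\end{lemma}

\begin{proof}
We can cover $X$ by at most $(n+1)^{m+1}$ open sets $U$ on which, after renumbering, $x_0\neq0$ and the functions $t_i=x_i/x_0$ for $1\leq i\leq m$ are \'etale coordinates. Fix $U$ and dehomogenize. We sample $f$ as
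\begin{align*}
f=f_0+g_1^pt_1+\dots+g_m^pt_m+g_{m+1}^p,
\end{align*}
where $f_0$ has the law of $f$, and the $g_i$ are independent and uniform among the elements of $R_{d'}$ vanishing on $Z$. Put $F_i=\partial f/\partial t_i=\partial f_0/\partial t_i+g_i^p$ for $i\leq m$, and put $F_{m+1}=f$.

Let $\cY_0$ be the set of irreducible components of $U$. Let $\cY_i$ consist of the reduced components of $Y\cap\{F_i=0\}$, for those $Y\in\cY_{i-1}$ on which $F_i$ is not identically zero. The members of $\cY_i$ have dimension $m-i$, and $\cY_i$ depends only on $f_0,g_1,\dots,g_i$.

By (F3) and Cramer's rule, the product of $F_i$ with a Jacobian minor is the restriction of a polynomial of degree at most $d+n\delta$. Choosing the equations in (F3) generally over $\overline\bF_q$, we can make this minor nonzero at any prescribed finite set of points of $U$. B\'ezout's theorem then bounds the total degree of $\cY_i$ by $\delta(d+n\delta)^i$.

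Suppose that $f\in\cT_P$ for a point $P\in U$ as in the statement. All the $F_i$ vanish at $P$, and $\cY_{m+1}$ is empty. So for some $i\leq m+1$, the function $F_i$ vanishes identically on a member $Y\in\cY_{i-1}$ containing $P$. Given $f_0,g_1,\dots,g_{i-1}$ and $Y$, this determines $g_i|_Y$. If $Y$ contains a point as in the statement, then the map $g_i\mapsto g_i|_Y$ has rank at least $K$, so the probability is at most $q^{-K}$. We conclude by summing over $U$, $i$ and $Y$.
\end{proof}

\section{Proof of the lower bounds}\label{sect:lower}

In this section $q$ and $n$ are fixed. We prove the following result.

\begin{theorem}\label{thm:lower}
Let $1\leq m<n$. For all large $\delta$, there is a smooth projective $X\subset\bP^n$ of pure dimension $m$ and degree between $2$ and $\delta$ with the following property.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $n=m+1$, then $X$ has no smooth section of degree at most $C^{-1}\sqrt{\log\delta}$, where $C=C(n,q)$.
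\item If $n\geq m+2$ and $d\leq\delta^\theta/\log\delta$, then $\zeta_X(m+1)\mu_d(\cP_X)$ is either $0$ or at least $2$. It is $0$ if $m\geq3$ or $(m,n)=(2,4)$.
\end{enumerate}
\end{theorem}

As in \cite[Theorem 3.1]{Poo04} and \cite{AF}, we force tangencies by prescribing tangent spaces. There are two steps.
\begin{enumerate}
\item We show that tangent spaces at all points of degree at most $r$ can be prescribed using equations of degree $O(q^r)$.
\item We choose these spaces so that every hypersurface of small degree is tangent to one of them.
\end{enumerate}

\subsection{Prescribing tangent spaces.}

\begin{lemma}\label{lem:construct}
Let $r$ be large and $Q=q^r$. Suppose that an $m$-dimensional subspace $V_P\subset T_P\bP^n$ is given for each closed point $P$ of degree at most $r$. Then there is a smooth complete intersection $X$ of $n-m$ hypersurfaces of degree $p(2n+1)Q+1$ such that $P\in X$ and $T_PX=V_P$ for all these $P$.
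\end{lemma}

\begin{proof}
Let $Z$ be the set of closed points of degree at most $r$. Let $z$ be any geometric point. For each $s\leq r$, some form of degree at most $nq^s$ is nonzero at $z$ and vanishes on $\bP^n(\bF_{q^s})\setminus\{z\}$. Indeed, if $z\notin\bP^n(\bF_{q^s})$, we take a suitable $x_ix_j^{q^s}-x_jx_i^{q^s}$. Otherwise we take $x_0\prod_{i\geq1}(x_0^{q^s-1}-x_i^{q^s-1})$, in coordinates over $\bF_{q^s}$ for which $z=[1:0:\dots:0]$.

Multiplying these forms over $s$, we find that every point of $Z$ is $2nQ$-isolated in $Z$. We also find that, for every $P\notin Z$, some element of $R_{2nQ}$ vanishes on $Z$ but not at $P$. Take $d=p(2n+1)Q+1$, so that $d'=2nQ+Q$. By Lemma~\ref{lem:interp}, we can prescribe the jets of $f\in R_d$ along $Z$ arbitrarily. Having done so, the jet at any $P$ with $r<\deg P\leq Q$ is still uniform. If $\deg P>Q$, then $h_{Z\cup\{P\}}(d')-h_Z(d')\geq h_P(Q)\geq Q$.

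Write each $V_P$ as the common kernel of independent covectors $\ell_{P,1},\dots,\ell_{P,n-m}$. We construct smooth varieties $X_0=\bP^n$ and $X_{j+1}=X_j\cap\{f_{j+1}=0\}$ such that
\begin{align*}
\omega_j\colonequals\sum_{P\in X_j,\ r<\deg P\leq Q}q^{-(n-j+1)\deg P}\leq\frac{2\cdot3^j}{Q}.
\end{align*}
This bound holds for $j=0$. Given $X_j$, choose $f_{j+1}\in R_d$ at random, subject to having value $0$ and differential $\ell_{P,j+1}$ at each $P\in Z$. The section is smooth along $Z$. By Lemma~\ref{lem:tail}, the probability that it fails to be smooth elsewhere is at most $\omega_j+Q^{O(1)}q^{-Q}=o(1)$. The expected value of $\omega_{j+1}$ is $\omega_j$, so $\omega_{j+1}\leq3\omega_j$ with probability at least $2/3$. Hence a suitable $f_{j+1}$ exists, and we take $X=X_{n-m}$.
\end{proof}

\subsection{Choosing the tangent spaces.}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
Let $d_0$ be large, put $r=2n(d_0+1)^2$, and fix a plane $\Pi\subset\bP^n$. The jets of $f$ at the points of $\Pi$ depend only on the class of $f$ modulo the square of the ideal of $\Pi$. The forms of degrees $1,\dots,d_0$ fall into at most $q^{r/2}$ such classes.

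Each of these forms vanishes on a geometrically irreducible curve in $\Pi$ of degree at most $d_0$, defined over $\bF_{q^j}$ for some $j\leq d_0$. Choose a multiple $s$ of $j$ with $r-d_0<s\leq r$. By Weil's bound \cite{AP96}, the curve has at least $q^s/2$ points over $\bF_{q^s}$. So the form vanishes on at least $q^{r/2}$ closed points of $\Pi$ of degree at most $r$.

We can therefore assign to each class $f$ a different such point $P$, and take $V_P$ to be a hyperplane in the kernel of $df$ at $P$. Choose the other $V_P$ arbitrarily. Lemma~\ref{lem:construct} gives a smooth hypersurface of degree $O(q^r)=\exp(O(d_0^2))$ with no smooth section of degree at most $d_0$.
\end{proof}

For part (b), we need a point count for singular hypersurfaces with good dependence on the degree.

\begin{lemma}\label{lem:count}
Let $m\geq2$, and let $Y\subset\bP^n$ be a hypersurface of degree $d$ over $\bF_Q$ whose non-smooth locus has dimension at most $n-m-1$. Then
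\begin{align*}
\#Y(\bF_Q)=Q^{n-1}\Bigl(1+O_n\Bigl(Q^{-1}+\sum_{k=m-1}^{n-1}d^{k+1}Q^{-k/2}\Bigr)\Bigr).
\end{align*}
\end{lemma}

\begin{proof}
Put $N=n-1$. The geometric $\ell$-adic cohomology of $Y$ agrees with that of $\bP^N$, Frobenius action included, in degrees $i<N$ and $i>2N-m+1$ \cite[\S3]{GL02}. The remaining degrees are $i=2N-k$ with $m-1\leq k\leq N$.

For a general hyperplane $H$ and $i>\dim Y$, the Gysin map $H^{i-2}(Y\cap H)(-1)\to H^i(Y)$ is surjective. This is Deligne's weak Lefschetz theorem; see \cite{WZ25}. Applying it $N-k$ times, we bound $\dim H^{2N-k}(Y)$ by the middle Betti number of a hypersurface of degree $d$ in $\bP^{k+1}$.

Wan and Zhang \cite{WZ25} proved that the compactly supported Betti numbers of any hypersurface of degree at most $d$ in $\mathbb A^j$ sum to at most $(d+1)^j$. Stratifying $\bP^{k+1}$ by affine spaces, we get $\dim H^{2N-k}(Y)=O_n(d^{k+1})$. By Deligne's theorem, the Frobenius eigenvalues on this group have absolute value at most $Q^{N-k/2}$. The trace formula gives the result.
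\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
Let $c\geq2$ be the least integer attaining the maximum in the definition of $\theta$. We construct $X$ inside a linear subspace $\bP^{m+c}$, so we may assume that $n=m+c$. Take $r$ maximal such that the varieties of Lemma~\ref{lem:construct} have degree at most $\delta$. Then $\delta\asymp Q^c$, and $d_0\colonequals\delta^\theta/\log\delta$ satisfies
\begin{align*}
d_0\asymp Q^{(c-1)/n}/r.
\end{align*}
Consequently, the number of forms of degree at most $d_0$ is $\exp(o(Q^{c-1}/r))$.

Any $X$ given by Lemma~\ref{lem:construct} contains at least $Q^n/2r$ closed points of degree $r$, so $\zeta_X(m+1)\geq\exp(Q^{c-1}/2r)$. Since $\mu_d(\cP_X)$ is either $0$ or at least $1/\#R_d$, the first assertion follows.

Now suppose that $m\geq3$. Comparing the values at $c$ and $c-1$ in the definition of $\theta$ gives $(c-1)^2<m+c$. Hence $(c-1)/n\leq1/3$: for $c\geq4$ use this inequality, and for $c\leq3$ use $m\geq3$. Thus $d_0=o(Q^{1/3})$. If instead $(m,n)=(2,4)$, then $d_0=o(Q^{1/4})$. In both cases, the error term in Lemma~\ref{lem:count} is $o(1)$ for $d\leq d_0$.

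Call a nonzero form $f$ of degree at most $d_0$ \emph{admissible} if the non-smooth locus of $\{f=0\}$ has dimension at most $n-m-1$. Only admissible forms can define smooth sections, since otherwise this locus meets $X$. An admissible form has $(1+o(1))Q^{n-1}$ zeros over $\bF_Q$, of which $O(d_0Q^{(n-1)/2})$ lie over proper subfields. So it vanishes on at least $Q^{n-1}/2r$ closed points of degree $r$.

Choose the $V_P$ independently and uniformly at random. At each of the points just counted, $df$ vanishes on $V_P$ with probability at least $(Q^{n-m}-1)/(Q^n-1)\geq Q^{-m}/2$. The probability that this happens at none of them is at most $\exp(-Q^{c-1}/4r)$. By the union bound, the $V_P$ can be chosen so that every admissible form is tangent to one of them. We conclude with Lemma~\ref{lem:construct}.
\end{proof}

\section{Proof of the upper bound}\label{sect:upper}

Let $X$ be as in Theorem~\ref{thm:density}. We will deduce \eqref{eq:main} from the following criterion.

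\begin{theorem}\label{thm:criterion}
There is a constant $C_0=C_0(m,p)$ with the following property. Let $a,L,d$ be positive integers with $L\geq\log(\delta d)$ and $d\geq C_0aL^3$. Suppose that
\begin{align}\label{eq:sparse}
w(Z)\leq L\,h_Z(a)\qquad\text{for every finite set $Z$ of closed points of $X$.}
\end{align}
Then $\zeta_X(m+1)\mu_d(\cP_X)=1+O(e^{-L})$, with an absolute implied constant.
\end{theorem}

\subsection{Comparing weights with Hilbert functions.}
We first verify \eqref{eq:sparse}. The use of standard monomials here is in the spirit of Nie and Wang \cite{NW15}.

\begin{proposition}\label{prop:sparse}
Let $\beta=\lceil2\delta^\theta\rceil$ and $a\geq1+2\beta\log_2(2\delta^{m+1})$. Then $w(Z)\leq(4+\log_2\delta)\,h_Z(a)$ for every finite set $Z$ of closed points of $X$.
\end{proposition}

\begin{proof}
The points of degree $s$ with $q^s>\delta$ have total weight at most $4$. There are at most $\log_2\delta$ other values of $s$. By (F1), it suffices to prove that
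\begin{align}\label{eq:footprint}
\#Y\leq Q^{m+1}h_Y(a)\qquad\text{whenever }Q=q^s\leq\delta,\quad Y\subset\bP^n(\bF_Q),\quad\#Y\leq2\delta Q^m,
\end{align}
where the Hilbert function is computed over $\bF_Q$.

Let $Y_i\subset Y$ be the set of points whose first nonzero coordinate is $x_i$. The forms $x_i\,g(x_i,\dots,x_n)$ vanish on $Y_{i'}$ for $i'>i$, so $h_Y(a)\geq\sum_ih_{Y_i}(a-1)$. It is therefore enough to show that $\#Y\leq Q^{m+1}h_Y(a-1)$ for a nonempty set $Y$ in an affine space of dimension at most $n$.

Let $\Delta$ be the set of exponents of the standard monomials of $Y$, for a graded monomial order. It is closed under decreasing coordinates, its entries are less than $Q$, and $\#\Delta=\#Y$. Moreover, $h_Y(a-1)$ is the number of elements of $\Delta$ of degree at most $a-1$. Each element has at most $\log_2\#\Delta$ nonzero entries. Hence $h_Y(a-1)\geq\#\Delta'$, where $\Delta'$ is the set of elements with all entries less than $2\beta$.

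Let $j$ be the largest number of entries $\geq\beta$ in an element of $\Delta$. If $j=0$, then $\Delta'=\Delta$. Otherwise $Q>\beta$ and $\#\Delta'\geq\beta^j$. Replacing every entry $u\geq\beta$ by $\beta+\lfloor(u-\beta)\beta/Q\rfloor$ defines a map $\Delta\to\Delta'$ with fibers of size at most $(2Q/\beta)^j$. Thus
\begin{align*}
\frac{\#\Delta}{\#\Delta'}\leq\min\Bigl\{\Bigl(\frac{2Q}{\beta}\Bigr)^j,\ \frac{2\delta Q^m}{\beta^j}\Bigr\}.
\end{align*}
If $j\leq m+1$, the first term is at most $Q^{m+1}$. Otherwise $j=m+c$ with $2\leq c\leq n-m$. The geometric mean of the two terms, with weights $1/c$ and $(c-1)/c$, is then at most
\begin{align*}
Q^{m+1}\,2^j\delta^{(c-1)/c}\beta^{-j}\leq Q^{m+1}(2\delta^\theta/\beta)^j\leq Q^{m+1}.
\end{align*}
This proves \eqref{eq:footprint}.
\end{proof}

\subsection{The sieve.}
Assume now the hypotheses of Theorem~\ref{thm:criterion}. Put
\begin{align*}
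r=4L,\qquad\rho=1000Lr,\qquad b=2\rho a.
\end{align*}
We may assume that $d\geq2(b+r)+1$. Let $T$ be the set of closed points of $X$ of degree at most $r$. For $P\in T$, define functions on $R_d$ by
\begin{align*}
\xi_P=\frac{w_P-\one_{\cT_P}}{1-w_P},\qquad W=\prod_{P\in T}(1+\xi_P)=\prod_{P\in T}\frac{1-\one_{\cT_P}}{1-w_P}.
\end{align*}
By Lemma~\ref{lem:interp}, we have $\bE\,\xi_P=0$ and $\bE|\xi_P|=2w_P$. We also have $0\leq1+\xi_P\leq e^{2w_P}$.

\begin{proposition}\label{prop:sieve}
We have $|\bE W-1|\leq e^{-L}$. If $Z$ is a finite set of closed points disjoint from $T$, and membership in $\cE\subset R_d$ depends only on the jets along $Z$, then
\begin{align*}
\bE[\one_\cE W]\leq2\,\mu_d(\cE)\,e^{h_Z(b)/10}.
\end{align*}
\end{proposition}

\begin{proof}
We expand $W=\sum_{S\subset T}\prod_{P\in S}\xi_P$ and group the sets $S$ by a greedy basis, as in the activity expansion of a matroid \cite{Cra69}.

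Order $T$. Run through $S$ in increasing order, and select a point if some element of $R_b$ vanishes on $Z$ and on the points already selected, but not at this point. Call a set $I$ \emph{greedy} if it is the output of this procedure for some $S$. Let $I_{<P}$ denote the points of $I$ preceding $P$. Let $I^+$ be the set of $P\in T\setminus I$ such that every element of $R_b$ vanishing on $Z\cup I_{<P}$ also vanishes at $P$. The sets with output $I$ are exactly those with $I\subset S\subset I\cup I^+$. Therefore
\begin{align*}
\bE[\one_\cE W]=\sum_{I\text{ greedy}}\tau(I),\qquad\tau(I)\colonequals\bE\Bigl[\one_\cE\prod_{P\in I}\xi_P\prod_{P\in I^+}(1+\xi_P)\Bigr].
\end{align*}

Fix a greedy set $I$ with $\#I=k$ and $\tau(I)\neq0$. Put $U=Z\cup I\cup I^+$, so that $h_U(b)=h_{Z\cup I}(b)\leq h_Z(b)+rk$. No point of $I^+$ is $b$-isolated in $U$, by the definition of $I^+$. No point $P\in I$ is $b$-isolated in $U$ either. Indeed, by Lemma~\ref{lem:interp}(b), $\xi_P$ would then be independent of all the other factors, and $\tau(I)$ would vanish. Lemma~\ref{lem:growth} now gives
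\begin{align}\label{eq:eta}
h_{I\cup I^+}(a)\leq\eta_k\colonequals\frac{2}{\rho}\bigl(h_Z(b)+rk\bigr).
\end{align}
In particular, $w(I^+)\leq L\eta_k$ by \eqref{eq:sparse}.

Each $P\in I$ is $(b+r)$-isolated in $Z\cup I_{<P}\cup\{P\}$, by Lemma~\ref{lem:interp}(a) and (c). So $\one_\cE$ and the $\xi_P$ for $P\in I$ are mutually independent, and
\begin{align}\label{eq:term}
|\tau(I)|\leq\mu_d(\cE)\,e^{2L\eta_k}\prod_{P\in I}2w_P.
\end{align}

We next sum over the sets $I$ of size $k$ with $h_I(a)\leq\eta_k$. Such a set has a subset $I'$ of size at most $\eta_k$ on which the same elements of $R_a$ vanish. Then $I$ lies in the set of common zeros in $T$ of these forms. That set depends only on $I'$, and it has weight at most $L\eta_k$ by \eqref{eq:sparse}. For any $\kappa>0$, we sum first over $I\setminus I'$ and then over $I'$, and obtain
\begin{align*}
\kappa^k\sum_I\prod_{P\in I}2w_P\leq\bigl(1+2\kappa\,w(T)\bigr)^{\eta_k}\,e^{2\kappa L\eta_k}.
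\end{align*}
Take $\kappa=e^3$, and recall that $w(T)\leq2\delta\leq2e^L$. Combining this with \eqref{eq:term}, we get
\begin{align*}
\sum_{\#I=k}|\tau(I)|\leq\mu_d(\cE)\,e^{-3k+50L\eta_k}\leq\mu_d(\cE)\,e^{-2k+h_Z(b)/10}.
\end{align*}
Summing over $k\geq0$ proves the second assertion.

For the first assertion, take $Z=\emptyset$ and $\cE=R_d$. Then $\tau(\emptyset)=1$. If $I\neq\emptyset$ and $\tau(I)\neq0$, then \eqref{eq:eta} forces $\eta_k\geq1$, that is, $k\geq500L$. Hence $|\bE W-1|\leq\sum_{k\geq500L}e^{-2k}\leq e^{-L}$.
\end{proof}

\subsection{Points of large degree.}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Replacing $\bP^n$ by the span of $X$, we may assume by (F2) that $n<\delta(m+1)$. Let $V=\prod_{P\in T}(1-w_P)$. Since $w(X\setminus T)\leq2\delta\,2^{-r}$, we have $V\zeta_X(m+1)=1+O(e^{-L})$. The function $VW$ is the indicator of the forms lying in no $\cT_P$ with $P\in T$. Hence
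\begin{align*}
\mu_d(\cP_X)/V=\bE W-\bE[\one_{\mathcal B}W],\qquad\text{where }\mathcal B=\bigcup_{P\notin T}\cT_P.
\end{align*}
By Proposition~\ref{prop:sieve}, it remains to prove that $\bE[\one_{\mathcal B}W]=O(e^{-L})$. We split the points $P\notin T$ into two classes.

If $P$ is $d'$-free, then $\mu_d(\cT_P)=w_P$, because $d\geq2d'+1$. We apply Proposition~\ref{prop:sieve} with $Z=\{P\}$ and $h_P(b)\leq\deg P$. These points contribute at most
\begin{align*}
\sum_{s>4L}4\delta q^{-s}e^{s/10}=O(\delta e^{-2L})=O(e^{-L}).
\end{align*}

Now consider the points that are not $d'$-free. Let $\rho'=C_1L$, where the integer $C_1=C_1(m)$ is chosen below. We take $C_0$ so large that $d'\geq2\rho'b$. Lemma~\ref{lem:growth} shows that each such point satisfies $h_P(d')\geq\rho'h_P(b)/2$.

Group these points according to the subspace $J\subset R_b$ of forms vanishing at $P$. Let $\cE_J$ be the union of the $\cT_P$ in the group of $J$, and let $s\geq1$ be the codimension of $J$. Since $R_d$ is finite, $\cE_J$ is already the union over a finite subset $Z$ of the group, and $h_Z(b)=s$. Proposition~\ref{prop:sieve} and Lemma~\ref{lem:tail} give
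\begin{align}\label{eq:group}
\bE[\one_{\cE_J}W]\leq2e^{s/10}\,e^{O_m(L)}\,q^{-\rho's/2}.
\end{align}

We now count the subspaces $J$ of codimension $s$. Over $\overline\bF_q$, the annihilator of $J$ is spanned by the evaluations at $s$ geometric points of $X$. So its Pl\"ucker point is an $\bF_q$-point in the image of $X^s$ under a rational map given by forms of multidegree $(b,\dots,b)$. The closure of this image has dimension at most $ms$, and its total degree is at most
\begin{align*}
\frac{(ms)!}{(m!)^s}(\delta b^m)^s\leq\bigl(\delta(bs)^m\bigr)^s.
\end{align*}
We have $s\leq\delta d^m$ by (F2). So by (F1), there are at most $e^{O_m(Ls)}q^{ms}$ subspaces $J$ of codimension $s$. If $C_1$ is large enough, the sum of \eqref{eq:group} over all $J$ is therefore at most $e^{-L}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Take the least integer $a$ allowed in Proposition~\ref{prop:sparse}, so that $a=O_m(\delta^\theta\log\delta)$. Take $L=\lceil C_2\log(\delta d)\rceil$, where $C_2$ is a large absolute constant. Then \eqref{eq:sparse} holds. The condition $d\geq C_0aL^3$ is satisfied for all $d\geq C\delta^\theta(\log\delta)^4$ if $C=C(m,p)$ is large, and Theorem~\ref{thm:criterion} gives \eqref{eq:main}. The optimality of $\theta$ follows from Theorem~\ref{thm:lower}(b).
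\end{proof}

\section{The case of hypersurfaces}\label{sect:hyp}

When $n=m+1$, we have $\theta=0$, and Theorem~\ref{thm:density} gives a smooth section of degree $O((\log\delta)^4)$. In this section we reach the correct order of magnitude. All constants depend only on $n$ and $p$.

\begin{theorem}\label{thm:hyp}
A smooth hypersurface $X\subset\bP^n$ of degree $\delta\geq2$, with $n\geq2$, has a smooth section of every degree $d\geq C\sqrt{\log\delta}$.
\end{theorem}

\subsection{Points on curves of small degree.}
In this range, Lemma~\ref{lem:tail} only handles points that impose $\gg d^2$ conditions. The next lemma deals with the remaining points that are not free, and its bound does not involve $\delta$.

\begin{lemma}\label{lem:curves}
There is $\varepsilon>0$ such that the following holds for all large $d$ and all integers $t$ with $\sqrt d\leq t\leq d'$. The union of the $\cT_P$, over the points $P\in X$ that are not $t$-free and satisfy $h_P(t)\leq\varepsilon t^2$, has measure at most $q^{-t/10n}$.
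\end{lemma}

\begin{proof}
Let $u=\lfloor t/n\rfloor$, and let $P$ be such a point. We use a theorem of Chardin and Philippon \cite{CP99}: the isolated points of the common zero set of any family of forms of degree $u$ on $\bP^n$ impose independent conditions on forms of degree $n(u-1)$. Since $P$ is not $t$-free, it lies on an $\bF_q$-irreducible variety $Y$ of positive dimension such that every element of $R_u$ vanishing at $P$ vanishes on $Y$. Thus
\begin{align*}
h_Y(u)=h_P(u)\leq4n^2\varepsilon u^2.
\end{align*}
If $\dim Y\geq2$, then $h_Y(u)\geq\binom{u+2}{2}$. So for small $\varepsilon$, the variety $Y$ is a curve, say of degree $\beta$. Cutting with a general hyperplane gives $h_Y(u)\geq\sum_{i=0}^u\min(i+1,\beta)\geq\frac u2\min(u,\beta)$. It follows that
\begin{align*}
\beta\leq8n^2\varepsilon u<u/2\qquad\text{and}\qquad h_P(u)\geq K\colonequals\beta u/2.
\end{align*}
In particular $\deg P>\beta^2$, so $P$ is a smooth point of $Y$.

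There are $q^{O(\beta^2)}$ irreducible curves $Y$ of degree $\beta$. To see this, choose an affine chart meeting $Y$ and a coordinate $y_1$ that is nonconstant on $Y$. Each pair $(y_1,y_j)$ satisfies a nonzero relation of degree at most $\beta$ on $Y$. The curve $Y$ is one of the at most $\beta^{n-1}$ components of the locus defined by these $n-1$ relations.

Fix $Y$, and suppose that $f\in\cT_P$ for one of the points $P$ attached to $Y$. There are three cases.
\begin{enumerate}[label=(\roman*)]
\item The form $f$ vanishes on $Y$. This has probability at most $q^{-K}$.
\item We have $T_PY\subset T_PX$. Then $f$ is tangent to $Y$ at $P$. By Lemma~\ref{lem:tail}, applied to the smooth locus of $Y$, this has probability at most $d^{O(1)}q^{-K}$.
\item Neither (i) nor (ii) holds. Condition on $f|_Y$, which leaves at most $\beta d$ candidates for $P$. For each of them, choose $v\in T_PX$ outside $T_PY$. By (F3), some $G\in R_\beta$ vanishes on $Y$ and has $dG(v)\neq0$. Adding $Gg$ to $f$, with $g\in R_{d-\beta}$, preserves $f|_Y$ and changes $df(v)$ by $dG(v)g(P)$. So $df(v)=0$ has conditional probability at most $q^{-h_P(d-\beta)}\leq q^{-K}$.
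\end{enumerate}
The total probability is at most $d^{O(1)}\sum_{1\leq\beta\leq8n^2\varepsilon u}q^{O(\beta^2)-\beta u/2}$. For small $\varepsilon$ and large $d$, this is at most $q^{-u/5}\leq q^{-t/10n}$.
\end{proof}

\subsection{Sieving the free points.}
We treat the remaining points with the Brun--Hooley sieve \cite{FH00}.

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
We may assume that $d$ is large. Put $t_j=\lfloor d/(2^jC_3)\rfloor$, where $C_3\geq2p$ is chosen below, and let $J$ be the last index with $t_J\geq\sqrt d$. For $0\leq j\leq J$, let $T_j$ be the set of $t_j$-free points $P\in X$ with
\begin{align*}
\varepsilon t_{j+1}^2<\deg P\leq\varepsilon t_j^2,
\end{align*}
where the lower bound is omitted for $j=J$. A point outside all the $T_j$ either has $h_P(t_0)>\varepsilon t_0^2$, or is covered by Lemma~\ref{lem:curves} with $t=t_j$ for some $j$. By Lemmas~\ref{lem:tail} and \ref{lem:curves}, the union of the $\cT_P$ over these points has measure at most
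\begin{align}\label{eq:discard}
(2n\delta d)^{O(1)}q^{-\varepsilon t_0^2}+(J+1)q^{-\sqrt d/10n}.
\end{align}

Since $X$ is a hypersurface, we have $w_P=q^{-n\deg P}$, so the points of degree $s$ have weight at most $2/s$. Thus $\lambda_j\colonequals w(T_j)$ satisfies $\lambda_j\leq5$ for $j<J$, and $\sum_j\lambda_j\leq5\log d$. Put $k_j=k+2j$ for $j<J$, and $k_J=2\lceil k\log d\rceil$. Here $k$ is an even absolute constant, so large that
\begin{align}\label{eq:truncation}
\sum_{j=0}^Je^{2\lambda_j}\frac{\lambda_j^{k_j+1}}{(k_j+1)!}\leq\frac12.
\end{align}

Consider any set with at most $k_j+1$ points in each $T_j$. By Lemma~\ref{lem:interp}(c) and (d), each of its points is isolated in it in degree
\begin{align*}
t_0+\sum_j(k_j+1)(t_j+1)=O(d/C_3)+O(\sqrt d\log d).
\end{align*}
We choose $C_3$ so that this is at most $(d-1)/2$ for large $d$. The events $\cT_P$, for $P$ in such a set, are then independent and have probabilities $w_P$.

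Let $N_j(f)$ be the number of $P\in T_j$ with $f\in\cT_P$. Put $u_j=\one_{N_j=0}$ and $v_j=\sum_{i=0}^{k_j}(-1)^i\binom{N_j}{i}$. Since $k_j$ is even, we have $0\leq u_j\leq v_j\leq u_j+\binom{N_j}{k_j+1}$, and hence
\begin{align*}
\prod_ju_j\geq\prod_jv_j-\sum_j\binom{N_j}{k_j+1}\prod_{i\neq j}v_i.
\end{align*}
By the previous paragraph, the expectation of the right side may be computed as if all the $\cT_P$ were independent. In that model, $\bE v_j\geq\bE u_j\geq e^{-2\lambda_j}$ and $\bE\binom{N_j}{k_j+1}\leq\lambda_j^{k_j+1}/(k_j+1)!$. Using \eqref{eq:truncation}, we obtain
\begin{align*}
\bE\prod_ju_j\geq\frac12\prod_je^{-2\lambda_j}\geq\frac12d^{-10}.
\end{align*}
This exceeds \eqref{eq:discard} when $d\geq C\sqrt{\log\delta}$ and $C$ is large. So some $f\in R_d$ lies in no $\cT_P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Part (a) follows from Theorems~\ref{thm:lower}(a) and \ref{thm:hyp}. Part (b) follows from Theorems~\ref{thm:lower}(b) and \ref{thm:density}.
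\end{proof}

\begin{thebibliography}{Mum70}

\bibitem[AF21]{AF} S. Asgarli and B. Freidin, \emph{On the proportion of transverse-free plane curves}, Finite Fields Appl. \textbf{72} (2021); arXiv:2009.13421.

\bibitem[AP96]{AP96} Y. Aubry and M. Perret, \emph{A Weil theorem for singular curves}, Arithmetic, geometry and coding theory (Luminy, 1993), de Gruyter, 1996, 1--7.

\bibitem[Bal03]{Bal03} E. Ballico, \emph{An effective Bertini theorem over finite fields}, Adv. Geom. \textbf{3} (2003), 361--363.

\bibitem[BK12]{BK12} A. Bucur and K. S. Kedlaya, \emph{The probability that a complete intersection is smooth}, J. Th\'eor. Nombres Bordeaux \textbf{24} (2012), 541--556.

\bibitem[BL20]{BL20} J. Bruce and W. Li, \emph{Effective bounds on the dimensions of Jacobians covering abelian varieties}, Proc. Amer. Math. Soc. \textbf{148} (2020), 535--551.

\bibitem[Cha89]{Cha89} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France \textbf{117} (1989), 305--318.

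\bibitem[CP99]{CP99} M. Chardin and P. Philippon, \emph{R\'egularit\'e et interpolation}, J. Algebraic Geom. \textbf{8} (1999), 471--481; erratum, \textbf{11} (2002), 599--600.

\bibitem[Cra69]{Cra69} H. Crapo, \emph{The Tutte polynomial}, Aequationes Math. \textbf{3} (1969), 211--229.

\bibitem[FH00]{FH00} K. Ford and H. Halberstam, \emph{The Brun--Hooley sieve}, J. Number Theory \textbf{81} (2000), 335--350.

\bibitem[Gab01]{Gab01} O. Gabber, \emph{On space filling curves and Albanese varieties}, Geom. Funct. Anal. \textbf{11} (2001), 1192--1200.

\bibitem[GL02]{GL02} S. R. Ghorpade and G. Lachaud, \emph{\'Etale cohomology, Lefschetz theorems and number of points of singular varieties over finite fields}, Mosc. Math. J. \textbf{2} (2002), 589--631.

\bibitem[Kat99]{Kat99} N. M. Katz, \emph{Space filling curves over finite fields}, Math. Res. Lett. \textbf{6} (1999), 613--624.

\bibitem[Mum70]{Mum70} D. Mumford, \emph{Varieties defined by quadratic equations}, Questions on algebraic varieties (C.I.M.E., Varenna, 1969), Cremonese, 1970, 29--100.

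\bibitem[MZ15]{MZ15} D. Mirandola and G. Z\'emor, \emph{Critical pairs for the product Singleton bound}, IEEE Trans. Inform. Theory \textbf{61} (2015), 4928--4937.

\bibitem[NW15]{NW15} Z. Nie and A. Y. Wang, \emph{Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry}, J. Combin. Theory Ser. A \textbf{134} (2015), 196--220.

\bibitem[Poo04]{Poo04} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. (2) \textbf{160} (2004), 1099--1127.

\bibitem[WZ25]{WZ25} D. Wan and D. Zhang, \emph{Betti number bounds for varieties and exponential sums}, arXiv:2501.12623.

\end{thebibliography}

\end{document}
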